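\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\ee}{\mathfrak e}
\newcommand{\ex}{\mathbf e}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Cl}{Cl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
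\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Special divisors on all models]{Mixed mock modularity of special divisors on all models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the modular completion of the generating series of special divisors on an arbitrary normal compactification of an orthogonal Shimura variety, with values in the class group. The toroidal case is due to Engel, Greer and Tayou. For maximal lattices we lift their theorem to Arakelov theory: Kudla's arithmetic series, with its Green functions unchanged, is a modular form valued in integrable adelic line bundles. Its arithmetic intersection numbers therefore exist and are modular. Both results come from a bound for the Kudla--Millson form at the boundary.
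\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix an even lattice $L$ of signature $(2,n)$ with $n\geq1$, and write $Q(\lambda)=\frac12\lambda\cdot\lambda$ and $k=1+\frac n2$. Let $\D$ be one of the two components of
\[
\{\C z\in\mathbb P(L_\C)\mid z\cdot z=0,\ z\cdot\bar z>0\}.
\]
Let $\Gamma\subset O(L)$ be a subgroup of finite index that preserves $\D$ and fixes $L^\vee/L$ pointwise, and put $X_\Gamma=\Gamma\backslash\D$. An \emph{index} is a pair $a=(\mu,m)$ with $\mu\in L^\vee/L$ and $m\in-Q(\mu)+\Z$. We set
\[
L_a=\{\lambda\in\mu+L\mid Q(\lambda)=-m\},\qquad q^a=e^{2\pi im\tau}\ee_\mu,\qquad y=\operatorname{Im}\tau .
\]
For $m>0$, the \emph{special divisor} $Z(a)$ is the $\Q$-divisor on $X_\Gamma$ whose pullback to $\D$ is $\sum_{\lambda\in L_a}\lambda^\perp$. For $o=(0,0)$, we let $Z(o)$ represent the dual of the Hodge bundle $\cL$. The remaining $Z(a)$ are zero.

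The series $\sum_a[Z(a)]q^a$ is a modular form of weight $k$ for the conjugate Weil representation $\bar\rho_L$, by Kudla--Millson \cite{KM} and Borcherds \cite{Bor99}. Engel, Greer and Tayou \cite{EGT} proved that the cohomology classes of the Zariski closures in a simplicial toroidal compactification form a mixed mock modular form, and they made the completion explicit. We show that their completion comes from a single modular form that lives on all models of $X_\Gamma$ at once.

We begin over $\C$. Let $S$ be a normal irreducible variety, $S^o\subset S$ a dense open subset, and $\alpha\colon S^o\to X_\Gamma$ a morphism whose image lies in no special divisor with $m>0$. For example, $S$ may be any normal compactification of $X_\Gamma$. For $a\neq o$, let $Z_S(a)$ be the closure of $\alpha^*Z(a)$. Let $[Z_S(o)]$ be the pullback of $\cL^{-1}$ from the Baily--Borel compactification, to which $S$ maps outside codimension two. Put
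\[
\Phi_S=\sum_a\,[Z_S(a)]\,q^a ,
\]
a series with coefficients in the class group $\Cl(S)_\Q$.

We attach two series to each prime divisor $D\subset S\setminus S^o$. Take a disc transverse to $D$ at a very general point. After a base change $t\mapsto t^d$, the punctured disc lifts to a neat cover of $X_\Gamma$. If its monodromy is trivial, we say that $D$ has Type I. Otherwise there is an isotropic line $I\subset L$ such that the monodromy is the translation by a vector $d\,b\,c$, where $b\in\Q_{>0}$ and $c$ is a primitive vector in the closed positive cone of $K=I^\perp/I$. We say that $D$ has Type II if $Q(c)=0$, and Type III if $Q(c)=N>0$. Define
\[
\mathcal C_D=
\begin{cases}
0&\text{in Type I},\\[2pt]
\frac b{12}\,E_2\uparrow\!\big(\Theta_{c^\perp/c}\big)&\text{in Type II},\\[2pt]
-\frac b2\uparrow\!\big(\Theta_{c^\perp}\otimes F_N^+\big)&\text{in Type III}.
\end{cases}
\]
These are the boundary terms of \cite{EGT}; the notation is recalled in \S\ref{s:weil}. Next, let $\tilde z(t)\in L_\C$ be a generator of the canonical extension of the Hodge line over the disc. For $j\geq1$, let
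\[
\Lambda_{D,j}=\{\lambda\in L^\vee\mid\lambda\text{ is monodromy invariant and }\lambda\cdot\tilde z(t)=O(t^j)\}.
\]
These lattices of limit Hodge classes are negative definite, and they vanish for large $j$. Define
\[
\vartheta_D=\frac1d\sum_{j\geq1}\ \sum_{0\neq\lambda\in\Lambda_{D,j}}q^{-Q(\lambda)}\ee_{\lambda+L}.
\]

\begin{theorem}\label{t:geom}
For all $n\geq 1$ and all $L$, $\Gamma$ and $S$ as above, the series
\[
\Phi_S+\sum_{D\subset S\setminus S^o}(\mathcal C_D+\vartheta_D)\,[D]
\]
is a weakly holomorphic modular form of weight $k$ and representation $\bar\rho_L$ with coefficients in $\Cl(S)_\Q$.
\end{theorem}

On a toroidal compactification all the $\vartheta_D$ vanish. We then recover the formula of \cite{EGT}, now in the class group for every $n$ and every fan. In general $\vartheta_D$ is a sum of modular forms of smaller weights, and it measures exactly the failure of that formula.

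\begin{corollary}\label{c:criterion}
Suppose that $S$ is projective. Then $\Phi_S+\sum_D\mathcal C_D[D]$ is modular of weight $k$ if and only if $\Lambda_{D,1}=0$ for every $D$. If $n\geq2$, $L$ is isotropic and $\Gamma$ is neat, this condition fails on some smooth compactification of $X_\Gamma$.
\end{corollary}

Our main result is arithmetic. Suppose that $L$ is isotropic, so that $X_\Gamma$ is not compact, and that $L$ is maximal among even lattices. The GSpin Shimura variety of $L$ then has a model $\cM$ over $\Z$, with special divisors $\cZ(a)$ \cite{AGHM,HM}. Kudla \cite{Ku97} equipped them with Green functions $G_a(y)$. He asked for an extension of these data to the boundary that has a modular generating series and can be intersected \cite{Ku04}.

For $n\geq2$ no single toroidal compactification can serve this purpose, even if log-log singularities are allowed as in \cite{BKK}; see Proposition \ref{p:sharp}. We use instead the adelic divisors of Yuan and Zhang \cite{YZ}, which are limits of arithmetic divisors over all projective models. Intersection numbers are defined for the \emph{integrable} ones, the differences of limits of nef divisors. To work with schemes, we pull everything back to a cover $X$ of $\cM_\Q$ of neat level.

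\begin{theorem}\label{t:arith}
Let $L$ be maximal and isotropic. Every pair $(\cZ(a),G_a(y))$ has a canonical extension to an integrable adelic divisor $\wh\cZ(a,y)$. The series
\[
\wh\Phi(\tau)=\sum_a\,[\wh\cZ(a,y)]\,q^a
\]
converges, and it transforms with weight $k$ and representation $\bar\rho_L$. On the generic fiber, its multiplicity along the toroidal divisor $D$ of a ray is the non-holomorphic part of the completion of $-\mathcal C_D$.
\end{theorem}

Convergence takes place in a Banach space that maps to the group of integrable classes, and on which all intersection numbers are continuous. The last assertion says that $\wh\Phi$ induces the completed series of \cite{EGT} on each toroidal compactification.

Integrability depends on a cancellation. The constant term of $\wh\Phi$ involves the Hodge bundle $\wh\cL$ with its Petersson metric, and $\wh\cL$ is already not integrable on the modular curve \cite{BuK}. Its log-log singularity is cancelled by the contribution of the isotropic vectors to $G_o(y)$.

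\begin{corollary}\label{c:numbers}
Let $W\subset X$ be a closed subvariety of dimension $l$, and let $\wh A_{j+1},\dots,\wh A_{l+1}$ be integrable adelic divisors. The arithmetic intersection numbers
\[
\big(\wh\Phi(\tau_1)\cdots\wh\Phi(\tau_j)\cdot\wh A_{j+1}\cdots\wh A_{l+1}\big)\big|_W
\quad\text{and}\quad
\wh\Phi(\tau_1)\cdots\wh\Phi(\tau_j)\cdot\wh\cL^{\,n+1-j}
\]
are finite, can be computed term by term, and transform with weight $k$ and representation $\bar\rho_L$ in each variable. The second is defined by the change of metric formula \eqref{e:hodge}.
\end{corollary}

Maximality is needed only for the facts about integral models that we quote. All our estimates hold for every lattice, but we do not prove Theorem \ref{t:arith} for non-maximal $L$. We do not consider cycles of higher codimension.

\subsection{Strategy of the proof}
Borcherds products express each pair $(Z(a),G_a(y))$ through finitely many fixed pairs, up to a principal divisor and a smooth function $u_a(y)$ on the open variety. The series $\sum u_a(y)q^a$ is modular at each very general point. What remains is to control it uniformly up to the boundary.

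Let $g_i$ be Green functions of the toroidal boundary divisors. Our key estimate bounds the Kudla--Millson form above and below by a multiple of
\[
\Omega=\Omega_0+dd^c\sum_T\Big(1+\sum_{i\in T}g_i^2\Big)^{1/2},
\]
where $\Omega_0$ is a K\"ahler form on the compactification and $T$ runs over sets of boundary divisors. It is proved by two successive Poisson summations.

We then show by pluripotential theory that any function of logarithmic growth whose curvature satisfies this bound defines an integrable adelic divisor. Moreover, the size of this divisor is controlled by the curvature and by finitely many values of the function. Theorem \ref{t:arith} follows. Theorem \ref{t:geom} is obtained by measuring the growth of the same functions along discs.

\subsection{Comparison with earlier work}
Bruinier and Zemel \cite{BZ} found holomorphic boundary corrections on toroidal compactifications by means of automorphic Green functions. Tayou \cite{Tay} carried their series over to integral models, using the work of Howard and Madapusi Pera \cite{HM} on Borcherds products.

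Garc\'ia \cite{Gar} treats the degrees of Noether--Lefschetz loci over a curve, by computing residues of Kudla's Green functions. Corollary \ref{c:slope} is a computation of the same kind, and Theorem \ref{t:geom} extends such formulas to linear equivalence on a base of any dimension. Decreasing chains of lattices are used to compute local intersection numbers in \cite{Tay}.

Ehlen and Sankaran \cite{ES} proved that Kudla's Green functions and the automorphic ones differ by the coefficients of a modular form. Together with \cite{HM}, this gives modularity on the open model $\cM$, where there is no intersection theory. Proposition \ref{p:relations} is a variant of their theorem.

For unitary groups of signature $(n,1)$, Kudla's Green functions have log-log growth at the boundary \cite{How}, and the compactified series is treated in \cite{ES}. For orthogonal groups, Du and Yang \cite{DY} handle modular curves. Berndt and K\"uhn \cite{BeK} met the failure of log-log growth on the product of two modular curves, and altered the Green functions by a partition of unity. For Hilbert modular surfaces, see Buck \cite{Buck}.

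The description of singular metrics by limits of toroidal divisors follows \cite{BBHJ,BuK}. What we add is the curvature bound, the integrability criterion, and their consequences in every dimension.

\subsection{Organization of the paper}
Section 2 contains the relations given by Borcherds products. Section 3 studies the Green functions and their curvature at the boundary. Section 4 proves the integrability criterion. The results of this introduction are deduced in Section 5.

\section{Vector-valued modular forms and Borcherds products}

This section fixes notation and establishes modularity on the open variety, in the form needed later.

\subsection{Weil representation and mock modular forms}\label{s:weil}
Put $\ex(w)=e^{2\pi iw}$. The Weil representation $\rho_L$ of $\mathrm{Mp}_2(\Z)$ on $\C[L^\vee/L]$ is normalized so that $\tau\mapsto\tau+1$ acts on $\ee_\mu$ by $\ex(Q(\mu))$. We call a function of $\tau$ \emph{modular} if it satisfies the transformation law of weight $k$ and representation $\bar\rho_L$. It need not be holomorphic. The components of a modular function are even in $\mu$.

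There are two standard intertwining operators between Weil representations \cite[\S2.1]{EGT}.
\begin{itemize}
\item For a sublattice of finite index in $\Lambda$, send $\ee_\gamma$ to $\ee_{\gamma+\Lambda}$ if $\gamma\in\Lambda^\vee$, and to $0$ otherwise.
\item For a primitive isotropic sublattice $I\subset L$ and a class $\gamma$ in the discriminant group of $I^\perp/I$, send $\ee_\gamma$ to the sum of the $\ee_\mu$ over the $\mu\in(L^\vee\cap I^\perp)/(L\cap I^\perp)$ above $\gamma$.
\end{itemize}
We write $\uparrow$ for any composite of these that lands in $\C[L^\vee/L]$.

For a negative definite lattice $\Lambda$, let $\Theta_\Lambda=\sum_{x\in\Lambda^\vee}q^{-Q(x)}\ee_{x+\Lambda}$. The series $E_2=1-24\sum\sigma_1(j)q^j$ has the completion $E_2^*=E_2-\frac3{\pi y}$ of weight $2$. Put
\[
\beta(t)=\frac1{2\pi}\int_1^\infty u^{-3/2}e^{-\pi tu}\,du .
\]
For $Q(c)=N>0$ there is a harmonic Maass form
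\[
F_N=F_N^++\sqrt{N/y}\,\sum_{j\in\Z}\beta(yj^2/N)\,q^{-j^2/4N}\ee_{jc/2N}
\]
of weight $\frac32$ and representation $\bar\rho_{\Z c}$, where $F_N^+$ is a Laurent series with rational coefficients; see \cite[Theorem 4.3]{BS} and \cite[\S2.3]{EGT}. We fix one for each $N$.

\subsection{Kudla's Green functions}
Until \S\ref{s:proofgeom}, $\Gamma$ is neat and $X=X_\Gamma$. A \emph{Green function} for a divisor is a function $G$ such that $G+\log|h|^2$ is smooth for each local equation $h$. Put
\[
R(\lambda,z)=\frac{2|\lambda\cdot z|^2}{z\cdot\bar z},\qquad Q_z(\lambda)=R(\lambda,z)-Q(\lambda).
\]
The majorant $Q_z$ is positive definite, its determinant does not depend on $z$, and
\begin{equation}\label{e:majorant}
Q_z\geq|Q|,\qquad(\lambda\cdot\lambda')^2\leq4Q_z(\lambda)Q_z(\lambda').
\end{equation}

We give $\cL$ the Petersson metric normalized as in \cite{HM}; thus $\|z\|^2$ is a constant multiple of $z\cdot\bar z$. Let $s$ be a formal root of a rational section of a power of $\cL$, of weight one, whose divisor on the Baily--Borel compactification contains no boundary component. Take $Z(o)=-\dv s$. With $E_1(t)=\int_t^\infty e^{-u}du/u$, define
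\begin{align*}
\Xi_a(y)&=\sum_{0\neq\lambda\in L_a}E_1\big(2\pi yR(\lambda,z)\big)-\delta_{a,o}\log y,\\
G_a(y)&=\Xi_a(y)+\delta_{a,o}\log\|s\|^2 .
\end{align*}
Then $G_a(y)$ is a Green function for $Z(a)$ on $X$ \cite{Ku97}. Its curvature, the smooth extension of $dd^cG_a(y)$, is the Kudla--Millson form
\begin{equation}\label{e:KM}
\begin{gathered}
\theta_a(y)=\sum_{\lambda\in L_a}\varphi(\lambda),\\
\varphi(\lambda)=e^{-2\pi yR}\Big(2\pi y\,\frac{dR\wedge d^cR}{R}+dd^c\log(z\cdot\bar z)\Big).
\end{gathered}
\end{equation}
The expression in parentheses is a polynomial of degree at most two in $\lambda$.

The Siegel theta series
\[
\Theta(\tau,z)=y\sum_a\sum_{\lambda\in L_a}e^{-2\pi yR(\lambda,z)}q^a
\]
has weight $k-2$ and representation $\bar\rho_L$. The lowering operator $\mathbf L=-2iy^2\partial_{\bar\tau}$ sends $\Xi_a(y)q^a$ to the term of index $a$ in $-\Theta$.

\subsection{Relations between special divisors}
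Let $\mathcal F_B$ be the standard fundamental domain of $\mathrm{SL}_2(\Z)$ truncated at height $B$. Let $\langle\,,\rangle$ be the bilinear form for which the $\ee_\mu$ are orthonormal. After shrinking $\Gamma$, we may assume that $X$ covers a component of the GSpin Shimura variety of $L$. The next statement is \cite[Theorem A]{HM}, which refines \cite[Theorem 13.3]{Bor98}. We have divided the Borcherds product by a power of $s$.

\begin{theorem}\label{t:borcherds}
Let $F=\sum_ac_F(a)q^{-m}\ee_\mu$ be weakly holomorphic of weight $2-k$ and representation $\rho_L$, with rational coefficients. There is an $h_F\in\C(X)^\times\otimes\Q$ with $\dv h_F=\sum_ac_F(a)Z(a)$ such that, away from the special divisors,
\[
-\log|h_F|^2=c_F(o)\log\|s\|^2+\lim_{B\to\infty}\Big(\int_{\mathcal F_B}\langle F,\Theta\rangle\,d\mathrm{vol}-c_F(o)\log B\Big).
\]
If $L$ is maximal and $s$ is defined on $\cM_\Q$, then $h_F$ can be taken to be defined on $\cM_\Q$, with divisor $\sum_ac_F(a)\cZ(a)$ on $\cM$. Here $\cZ(o)=-\dv s$.
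\end{theorem}

Consider the weakly holomorphic modular forms of weight $k$ and representation $\bar\rho_L$ that have no terms with $m<-1$. They form a finite dimensional space with a rational basis \cite{McG}. Choose such a basis $f_j=\sum_af_j(a)q^a$, and indices $a_j$, so that $f_i(a_j)=\delta_{ij}$. Call $z\in\D$ \emph{generic} if it is orthogonal to no nonzero vector of $L$.

\begin{proposition}\label{p:relations}
For each index $a$ there is a function $h_a$ as in Theorem \ref{t:borcherds} such that
\[
\dv h_a=Z(a)-\sum_jf_j(a)Z(a_j),
\]
with the same identity on $\cM$ if $L$ is maximal. Moreover, the smooth functions
\begin{equation}\label{e:ua}
u_a(y)=G_a(y)-\sum_jf_j(a)G_{a_j}(1)+\log|h_a|^2
\end{equation}
on $X$ have the following property: at every generic point, $\sum_au_a(y)q^a$ is the Fourier series of a smooth modular function.
\end{proposition}

\begin{proof}
For $m<-1$ take $h_a=1$. For $m\geq-1$, the finite combination of indices $[a]-\sum_jf_j(a)[a_j]$ annihilates every $f_i$. Symmetrize it under $\mu\mapsto-\mu$. By Serre duality, the result is the family of coefficients $c_F(a')$, $m'\geq-1$, of a weakly holomorphic form $F$. This is \cite[Theorem 3.1]{Bor99} in weight $k+12$, applied to $F/\Delta$. By \cite{McG} we may take $F$ rational. Put $h_a=h_F$.

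Fix a generic $z$. We first construct a smooth modular $V$ with $\mathbf LV=-\Theta$. The series
\[
\sum_{m\leq0}\Xi_a(y)q^a+\sum_{m>0}\big(\Xi_a(y)-\Xi_a(1)\big)q^a
\]
converges with its derivatives for $y>1$, by comparison with the theta series of $Q_z$. The operator $\mathbf L$ sends it to $-\Theta$. Cutting it off and summing over translates, we get a smooth modular $V_0$ that agrees with it for large $y$. Then $\mathbf LV_0+\Theta$ vanishes near the cusp.

Let $\mathcal V$ be the vector bundle on the compactified modular orbifold whose local sections are the forms of weight $k$ and representation $\bar\rho_L$ with no terms $m<-1$. The group $H^1(\mathcal V)$ is dual to the space of holomorphic forms of weight $2-k$ with all exponents greater than $1$. Division by $\Delta$ shows that this space is zero. Hence $\mathbf LV_0+\Theta=\mathbf LV_1$ for a smooth section $V_1$ of $\mathcal V$, which is holomorphic near the cusp. Put $V=V_0-V_1=\sum_aV_a(y)q^a$. Then
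\[
V_a(y)=\Xi_a(y)-b_a,
\]
where the $b_a$ are constants that vanish for $m<-1$.

By Stokes' theorem,
\[
\int_{\mathcal F_B}\langle F,\Theta\rangle\,d\mathrm{vol}=-\sum_{a'}c_F(a')V_{a'}(B).
\]
As $B\to\infty$ we have $\sum_{a'}c_F(a')\Xi_{a'}(B)=-c_F(o)\log B+o(1)$. This follows by dominated convergence, since $c_F(a')=O(e^{|m'|})$ and $R\geq Q_z\geq|m'|$ on $L_{a'}$ when $m'\leq0$. So the limit in Theorem \ref{t:borcherds} is $\sum_{a'}c_F(a')b_{a'}=b_a-\sum_jf_j(a)b_{a_j}$. It follows that
\[
u_a(y)=V_a(y)-\sum_jf_j(a)V_{a_j}(1)
\]
for every $a$. Thus $\sum_au_a(y)q^a$ is the Fourier series of $V-\sum_jV_{a_j}(1)f_j$.
\end{proof}

\section{Green functions at the toroidal boundary}

Here we expand $G_a(y)$ near the boundary and prove the curvature bound, Theorem \ref{t:curvature}. We assume that $L$ is isotropic. Implied constants may depend on the chart, and locally uniformly on $y$.

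\subsection{Boundary charts}\label{s:charts}
Let $I=\Z\delta\subset L$ be primitive isotropic and $K=I^\perp/I$. Choose an isotropic $\delta'\in L_\Q$ with $\delta\cdot\delta'=1$, and identify $K_\Q$ with $\{\delta,\delta'\}^\perp$. The map
\[
z\longmapsto\tilde z=\delta'+z-Q(z)\delta
\]
identifies $K_\R+iC_K$ with $\D$, where $C_K$ is the positive cone. Write
\[
Y=\operatorname{Im}z,\qquad r=\sqrt{Q(Y)},\qquad Q_Y(x)=\frac{(x\cdot Y)^2}{2r^2}-Q(x).
\]
Then $\tilde z\cdot\ol{\tilde z}=4r^2$. The form $Q_Y$ is a majorant on $K_\R$ and satisfies the analogue of \eqref{e:majorant}.

For $\lambda\in L^\vee\cap\delta^\perp$ we always denote by $x$ the image of $\lambda$ in $K^\vee$, and we put $w_\lambda=\lambda\cdot\tilde z$. Then
\[
\operatorname{Im}w_\lambda=x\cdot Y,\qquad w_{\lambda+\delta}=w_\lambda+1,\qquad R(\lambda,z)=|w_\lambda|^2/2r^2 .
\]
Let $K_a=(L_a\cap\delta^\perp)/\Z\delta$. The fibers of $K_a\to K^\vee$ have bounded size.

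Let $\ol X=X_\Gamma^\Sigma$ be a smooth projective toroidal compactification \cite{AMRT}. After subdividing, we may assume that each cone has at most one isotropic ray, and that the rays of a cone give distinct boundary components.

Let $\sigma\in\Sigma_I$ be a maximal cone. It is spanned by a basis $c_1,\dots,c_n\in K$ of the lattice of translations in $\Gamma$. If one of these is isotropic, we call it $c_1$. Given $c_0\in C_K\cap K_\Q$, write
\[
z=ic_0+\sum_{j=1}^nz_jc_j,\qquad t_j=\ex(z_j),\qquad v_j=\operatorname{Im}z_j .
\]
We call the closed polydisc $|t_j|\leq1$ a \emph{chart}. On it $Y=c_0+\sum v_jc_j$ with $v_j\geq0$, and we take $\operatorname{Re}z$ bounded.

By the construction of $\ol X$, a neighborhood of the chart maps to $\ol X$ by a local isomorphism. The boundary pulls back to $t_1\cdots t_n=0$, and $\tilde z$ generates the canonical extension of $\cL$. Every point of $\ol X$ lies in the interior of a chart. This includes the points of Type II, because every isotropic plane contains an isotropic line. We fix finitely many charts whose interiors cover $\ol X$. Put $\tilde\sigma=\R_{\geq0}c_0+\sigma$, and let $|\cdot|$ denote fixed Euclidean norms.

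\begin{lemma}\label{l:basic}
There is a constant $C$ such that the following hold.
\begin{enumerate}
\item On a chart we have $|Y|\ll r^2\ll|Y|^2$, and
\[
Q_z(\lambda)\gg|Y|^{-C}|\lambda|^2,\qquad Q_Y(x)\gg|Y|^{-C}|x|^2 .
\]
If $\lambda\in L^\vee$ and $\lambda\cdot\delta\neq0$, then $Q_z(\lambda)\geq r^2/2$.
\item Suppose that $c_1$ is isotropic. Let $Y\in\tilde\sigma\cap C_K$ with $|Y|\asymp1$, and put $p=c_1\cdot Y$. Then $r^2\asymp p$ and $Q_Y(x)\gg p^C|x|^2$. If $x\in K^\vee$ and $x\cdot c_1\neq0$, then $Q_Y(x)\gg1/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
All products $c_j\cdot c_l$ are nonnegative. In (1) we therefore have $2r^2\geq c_0\cdot Y\gg|Y|$. In (2), write $Y=v_1c_1+Y'$ with $Y'$ in the cone spanned by the other $c_j$. Then $p\asymp|Y'|$ and $Q(Y')\asymp p^2$, so $r^2=v_1p+Q(Y')\asymp p$.

The coefficients of the majorants are thus polynomially bounded in $|Y|$ in case (1), and in $1/p$ in case (2). Their determinants are constant, which gives the lower bounds by $|\lambda|^2$ and $|x|^2$. The last claim of each part follows from \eqref{e:majorant}, since $Q_z(\delta)=1/2r^2$ and $Q_Y(c_1)=p^2/2r^2$.
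\end{proof}

\subsection{Expansion of the Green functions}
For $Y\in C_K$ define
\[
\phi_a(Y,y)=\frac r{2\sqrt y}\sum_{\lambda\in K_a}\beta\Big(\frac{y\,(x\cdot Y)^2}{r^2}\Big).
\]
The sum converges because $\beta(t)\leq e^{-\pi t}$. It is continuous in $Y$ and homogeneous of degree one.

\begin{lemma}\label{l:phi}
The function $\phi_a(\cdot,y)$ extends continuously to $\tilde\sigma$. For a primitive vector $c\in K\cap\tilde\sigma$,
\[
\sum_a\phi_a(c,y)q^a=
\begin{cases}
\frac12\uparrow\!\big(\Theta_{c^\perp}\otimes(F_N-F_N^+)\big)&\text{if }Q(c)=N>0,\\[3pt]
\frac1{4\pi y}\uparrow\!\big(\Theta_{c^\perp/c}\big)&\text{if }Q(c)=0.
\end{cases}
\]
\end{lemma}

\begin{proof}
The first formula is the decomposition of $x$ along $c^\perp\oplus\Z c$.

Now let $c$ be isotropic and let $Y\to c$ inside $\tilde\sigma$; compare \cite[\S2.7]{EGT}. Put $p=c\cdot Y$. The proof of Lemma \ref{l:basic} shows that $r^2/p\to1$. By part (2) of that lemma, the terms with $x\cdot c\neq0$ contribute $o(1)$. The other terms form finitely many orbits under translation by $\Z c$. Each orbit gives a Riemann sum of mesh $p\sqrt y/r\to0$ for $\int_\R\beta(t^2)\,dt=\frac1{2\pi}$. Its contribution is therefore asymptotic to
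\[
\frac r{2\sqrt y}\cdot\frac r{p\sqrt y}\cdot\frac1{2\pi},
\]
which tends to $\frac1{4\pi y}$. The orbits are counted by the coefficients of $\uparrow\!(\Theta_{c^\perp/c})$.
\end{proof}

Let $w^+=\pm w$, with the sign chosen so that $\operatorname{Im}w^+\geq0$.

\begin{proposition}\label{p:expansion}
Fix $a$ and a chart. There is a finite set $\mathcal E\subset K_a\setminus\{0\}$ such that $|x\cdot Y|\geq1$ on the chart for all other nonzero $\lambda\in K_a$, and such that for large $|Y|$
\[
G_a(y)=4\pi\phi_a(Y,y)-\sum_{\lambda\in\mathcal E}\log\big|1-\ex(w_\lambda^+)\big|^2+\delta_{a,o}\log|s/\tilde z|^2+O(1).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{l:basic}(1), the vectors with $\lambda\cdot\delta\neq0$ contribute $O(1)$.

Put $A=y/r^2$ and let $w=\xi+i\eta\notin\Z$. We have $E_1(\pi A|w|^2)=\int_A^\infty e^{-\pi t|w|^2}dt/t$. Apply Poisson summation under the integral, and use
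\[
\int_0^\infty t^{-3/2}e^{-\pi t\eta^2-\pi j^2/t}\,dt=\frac{e^{-2\pi|j\eta|}}{|j|}\qquad(j\neq0).
\]
This gives
\begin{multline}\label{e:poisson}
\sum_{j\in\Z}E_1(\pi A|w+j|^2)=\frac{2\pi}{\sqrt A}\,\beta(A\eta^2)-\log|1-\ex(w^+)|^2\\
-\sum_{j\neq0}\ex(j\xi)\int_0^At^{-3/2}e^{-\pi t\eta^2-\pi j^2/t}\,dt .
\end{multline}
Since $t\eta^2+1/2t\geq|\eta|$, the last sum is $O(e^{-\epsilon r^2-|\eta|})$ for some $\epsilon>0$. We take $w=w_\lambda$ and sum over the nonzero $\lambda\in K_a$. By Lemma \ref{l:basic}(1), $\sum_\lambda e^{-|x\cdot Y|}$ grows at most polynomially in $|Y|$. So these errors add up to $O(1)$.

The class $\lambda=0$ occurs only for $a=o$. Remove the term $j=0$ on the left of \eqref{e:poisson} and let $w\to0$. We find
\[
\sum_{j\neq0}E_1(\pi Aj^2)=\frac{2\pi}{\sqrt A}\,\beta(0)+\log y-\log r^2+O(1).
\]
The two logarithms cancel against those in
\[
-\log y+\log\|s\|^2=-\log y+\log r^2+\log|s/\tilde z|^2+O(1).
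\]
This proves the formula with $K_a\setminus\{0\}$ in place of $\mathcal E$.

Suppose that $x\cdot c_j>0>x\cdot c_l$ for some $0\leq j,l\leq n$. Then $c_j$ and $c_l$ span a plane of signature $(1,1)$. Let $x'$ be the component of $x$ orthogonal to it. Inverting the Gram matrix of the plane gives
\[
m=-Q(x)\gg|x\cdot c_j|\,|x\cdot c_l|+|x'|^2 .
\]
The numbers $x\cdot c_j$ and $x\cdot c_l$ are nonzero and have bounded denominators, so only finitely many $x$ occur. Also, only finitely many $x$ satisfy $|x\cdot c_0|<1$. Let $\mathcal E$ consist of the nonzero $\lambda$ of these two kinds. For the others $|x\cdot Y|\geq|x\cdot c_0|\geq1$, and their logarithms add up to $O(\sum e^{-2\pi|x\cdot c_0|})=O(1)$.
\end{proof}

Let $\gamma_a$ be a Green function on $\ol X$ for the closure of $Z(a)$.

\begin{corollary}\label{c:growth}
On each chart,
\[
G_a(y)-\gamma_a=4\pi\phi_a(Y,y)-4\pi\ell_a(v)+O(1)=O(|Y|).
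\]
Here $\ell_a$ is homogeneous, piecewise linear, and zero on the coordinate axes. It vanishes identically if $m\leq0$.
\end{corollary}

\begin{proof}
Apply the proposition to a slightly larger chart. For $\lambda\in\mathcal E$ put $x_j^\pm=\max(\pm x\cdot c_j,0)$. Then $\ex(w_\lambda)=\kappa_\lambda t^{x^+-x^-}$ with $\kappa_\lambda\in\C^\times$. The polynomial $P_\lambda=t^{x^-}-\kappa_\lambda t^{x^+}$ is divisible by no $t_j$. Hence $(s/\tilde z)^{-\delta_{a,o}}\prod_{\mathcal E}P_\lambda$ is an equation for the closure of $Z(a)$ near the boundary. Moreover
\[
|1-\ex(w_\lambda^+)|=\frac{|P_\lambda|}{\max(|t^{x^-}|,|\kappa_\lambda t^{x^+}|)} .
\]
So we may take $\ell_a(v)=\sum_{\mathcal E}\min\big(\sum_jx_j^+v_j,\sum_jx_j^-v_j\big)$. If $m\leq0$, then $x$ does not change sign on $C_K$, and $\ell_a=0$. The bound $O(|Y|)$ follows from Lemma \ref{l:phi}.
\end{proof}

Consider a holomorphic disc in $\ol X$ whose punctured disc lies in $X$ and in no special divisor, and whose center is not on $\dv s$. The \emph{slope} of a function $G$ along the disc is
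\[
\nu(G)=\lim_{t\to0}\frac{G(t)}{-\log|t|^2}.
\]
In a chart containing the center, the monodromy of the disc is the translation by $c=\sum_j\ord_0(t_j)\,c_j\in\sigma$.

\begin{corollary}\label{c:slope}
We have
\[
\nu(G_a(y))=\phi_a(c,y)+\sum_\lambda\ord_0\big(\lambda\cdot\tilde z(t)\big),
\]
where $\lambda$ runs over the nonzero monodromy invariant vectors of $L_a$. The invariant $\lambda\in L^\vee$ with $\lambda\cdot\tilde z(t)=O(t^j)$ form a negative definite lattice for $j\geq1$, which is zero for large $j$.
\end{corollary}

\begin{proof}
If $c=0$, the formula restates that $G_a(y)$ is a Green function, and the lattices are orthogonal to a positive plane.

Let $c\neq0$. Then $4\pi Y=-c\log|t|^2+O(1)$, so the first term in Proposition \ref{p:expansion} has slope $\phi_a(c,y)$. If $x\cdot c\neq0$, then $\ex(w_\lambda^+)\to0$. The invariant vectors are those with $\lambda\cdot\delta=0$ and $x\cdot c=0$. For these, $w_\lambda$ is holomorphic at $t=0$, and the logarithm has slope $\ord_0(1-\ex(w_\lambda))=\sum_{j\in\Z}\ord_0(w_{\lambda+j\delta})$. This proves the formula.

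The space $c^\perp$ is negative semidefinite. If $x\cdot c=0$ and $Q(x)=0$, then $x$ is a multiple of $c$, and $|x\cdot Y|\geq|x\cdot c_0|$. So $w_\lambda(0)=0$ forces $x=0$, and then $\lambda=0$. This proves definiteness.

In both cases the lattices are saturated and decreasing, and their intersection is zero. Hence they eventually vanish.
\end{proof}

\subsection{The curvature bound}
For a real vector $v$ and a set $T$ of its coordinates, let $v_T$ be the corresponding projection. Define the convex functions
\[
\cN(v)=\sum_T\sqrt{1+|v_T|^2},\qquad\cN_\infty(v)=\sum_T|v_T| .
\]
They are Lipschitz, and their difference is bounded. We will use
\begin{equation}\label{e:hess}
\big(\Hess\sqrt{1+|v|^2}\big)(w)=\frac{|w|^2+|v\wedge w|^2}{(1+|v|^2)^{3/2}} .
\end{equation}
For a function of $\operatorname{Im}z$, the form $dd^c$ is a fixed positive multiple of the Hermitian extension of the Hessian.

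\begin{theorem}\label{t:curvature}
On each chart, uniformly in $a$,
\[
\pm e^{-2\pi my}\,\theta_a(y)\ll e^{-\pi|m|y}\,dd^c\cN(v).
\]
\end{theorem}

\begin{proof}
Each term below carries a factor $e^{-2\pi yQ_z(\lambda)}$ or $e^{-2\pi yQ_Y(x)}$, or else a factor $e^{-2\pi my}$ with $m\geq0$. By \eqref{e:majorant}, half of this exponent provides $e^{-\pi|m|y}$. We use the other half to estimate the sums.

\emph{First step: summation along $\delta$.} In the coordinates $z_j$, the coefficients of the polynomial in \eqref{e:KM} grow polynomially in $|Y|$. By Lemma \ref{l:basic}(1), the vectors with $\lambda\cdot\delta\neq0$ contribute a form with coefficients $O(e^{-\epsilon|Y|})$.

For $\lambda\in K_a$, apply Poisson summation to $\kappa\mapsto\varphi(\lambda+\kappa\delta)$. This function is a quadratic polynomial times $e^{-\pi y|w_\lambda+\kappa|^2/r^2}$. After multiplication by $e^{-2\pi my}$, the term of frequency $j$ is at most a polynomial in $|j|$, $|x|$ and $|Y|$ times
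\[
e^{-\pi j^2r^2/y}\,e^{-2\pi yQ_Y(x)} .
\]
So the nonzero frequencies also contribute $O(e^{-\epsilon|Y|})$. Both errors are admissible, because $\Hess\cN\gg|Y|^{-3}$ by \eqref{e:hess}.

For $x\cdot Y\neq0$, the term of frequency zero is $dd^c$ of the first term on the right of \eqref{e:poisson}. The function $\psi(t)=|t|+\beta(t^2)$ is smooth, with
\[
\psi''=2e^{-\pi t^2},\qquad\psi-t\psi'=\tfrac1\pi e^{-\pi t^2}.
\]
By continuity, the term of frequency zero is everywhere equal to $2\pi\,dd^c$ of $\frac r{\sqrt y}\,\psi(\sqrt y\,x\cdot Y/r)$. The Hessian of this function is
\begin{equation}\label{e:Hx}
H_x(W)=\frac{e^{-\pi y(x\cdot Y)^2/r^2}}{r\sqrt y}\Big(2y\,(x\cdot W^\perp)^2+\frac{W^\perp\cdot W^\perp}{2\pi}\Big),
\end{equation}
where $W^\perp$ is the projection of $W$ to $Y^\perp$. It remains to bound
\[
H=e^{-2\pi my}\sum_{\lambda\in K_a}H_x .
\]

\emph{Second step: homogeneity.} Write $Y=\sum_{j=0}^nv_jc_j$ and $W=\sum_{j=0}^nw_jc_j$, with $\mathbf v\in\R_{\geq0}^{n+1}$ and $\mathbf w\in\R^{n+1}$. The chart is the slice $v_0=1$. The form $H$ is homogeneous of degree $-1$ in $\mathbf v$, and $\mathbf v$ lies in its radical.

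The Hessian of $|\mathbf v|$ is $1/|\mathbf v|$ times the squared distance from $\mathbf w$ to $\R\mathbf v$. Hence any form with these two properties that is bounded on $|\mathbf v|=1$ is $O(\Hess|\mathbf v|)$. On the slice, it is $O(\Hess\sqrt{1+|v|^2})$. If $\sigma$ has no isotropic ray, then $|\mathbf v|=1$ confines $Y$ to a compact subset of $C_K$, and the proof is complete.

\emph{Third step: summation along $c_1$.} Suppose that $c_1$ is isotropic. Let $|\mathbf v|=1$ and $p=c_1\cdot Y>0$. By Lemma \ref{l:basic}(2), the terms with $x\cdot c_1\neq0$ contribute $O(p^{-C}e^{-\epsilon/p})=O(1)$.

The other terms have $m\geq0$. They fall into polynomially many orbits under translation by $\Z c_1$, with representatives satisfying $|x|^2\ll1+m$. Apply Poisson summation to $\kappa\mapsto H_{x+\kappa c_1}$. The frequency $j$ carries the factor $e^{-\pi j^2r^2/yp^2}$. So the nonzero frequencies again contribute $O(p^{-C}e^{-\epsilon/p})$.

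To compute the frequency zero, replace $W$ by $W'=W-\frac{c_1\cdot W}pY$, which does not change \eqref{e:Hx}. Then $c_1\cdot W'=0$, and
\[
c_1\cdot W^\perp=-\frac{p\,(W'\cdot Y)}{2r^2},\qquad W^\perp\cdot W^\perp=W'\cdot W'-\frac{(W'\cdot Y)^2}{2r^2}.
\]
Translate $x$ by a real multiple of $c_1$ so that $x\cdot Y=0$. The Gaussian in $\kappa$ then has mass $r/(p\sqrt y)$ and variance $r^2/(2\pi yp^2)$. The two terms in $(W'\cdot Y)^2$ cancel, and we obtain
\begin{equation}\label{e:typeII}
\int_\R H_{x+\kappa c_1}(W)\,d\kappa=\frac1p\Big(2(x\cdot W')^2+\frac{W'\cdot W'}{2\pi y}\Big).
\end{equation}

Let $H'$ be $e^{-2\pi my}$ times the sum of the forms \eqref{e:typeII} over the orbits. We have shown that $H-H'$ is bounded on $|\mathbf v|=1$, so the second step applies to it.

The right side of \eqref{e:typeII} depends on $Y$ and $W$ only modulo $c_1$. Thus $H'$ is a form in the variables $\mathbf v'=(v_j)_{j\neq1}$. It is homogeneous of degree $-1$ and has $\mathbf v'$ in its radical. It is bounded on $|\mathbf v'|=1$, because $p\asymp|\mathbf v'|$. The second step, applied in these variables, bounds it by the Hessian of $\sqrt{1+|v_T|^2}$ with $T=\{2,\dots,n\}$.
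\end{proof}

\section{Growth estimates and an integrability criterion}

This section shows that a curvature bound of the above shape controls a function up to the boundary, and makes it an integrable adelic divisor. Special divisors play no role here.

\subsection{A Banach space of functions}
We allow $\ol X$ to be a finite disjoint union of compactifications as in \S\ref{s:charts}. Let $(D_i)_{i\in\cI}$ be effective $\Q$-divisors without common components whose supports make up the boundary. We require that in each chart the $n$ coordinate hyperplanes belong to distinct $D_i$. For instance, the $D_i$ may be the irreducible boundary components.

Let $|\Sigma|\subset\R^\cI$ be the union of the orthants $\R_{\geq0}^T$ for which $\bigcap_{i\in T}D_i\neq\emptyset$. Choose Green functions $g_i\geq0$ for the $D_i$, supported so close to $D_i$ that $g=(g_i)$ maps $X$ into $|\Sigma|$. On a chart, $g-\iota(v)$ extends smoothly across the boundary, where $\iota$ is a diagonal linear isomorphism from $\R_{\geq0}^n$ onto a maximal orthant of $|\Sigma|$. Put
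\[
\Omega=\Omega_0+dd^c\cN(g),
\]
where $\Omega_0$ is a sufficiently large K\"ahler form on $\ol X$. If $X$ is compact, then $\cI=\emptyset$ and $\Omega=\Omega_0$.

\begin{lemma}\label{l:compare}
On each chart, $\Omega\asymp\Omega_0+dd^c\cN(v)$.
\end{lemma}

\begin{proof}
The form $dd^c\cN(g)$ is the sum of $\sum_i\partial_i\cN(g)\,dd^cg_i$, which is absorbed by $\Omega_0$, and a positive multiple of $\Hess\cN$ evaluated on $\partial g$. In \eqref{e:hess}, change $v$ by $O(1)$ and $w$ by a vector $w'$. The new value is at most a constant times the old value, plus $O(|w'|^2)$. An invertible diagonal change of variables alters \eqref{e:hess} by a bounded factor. Apply these remarks in both directions to $g_T$ and $\iota(v)_T$.
\end{proof}

For a real $(1,1)$-current $\theta$ on $X$, let $\|\theta\|_\Omega$ be the least $C$ with $\pm\theta\leq C\Omega$.

\begin{definition}
Let $\cT$ be the Banach space of continuous functions $u\colon X\to\R$ for which
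\[
\|u\|=\max\Big(\sup_X\frac{|u|}{1+|g|},\ \|dd^cu\|_\Omega\Big)<\infty .
\]
\end{definition}

\begin{proposition}\label{p:recession}
Let $u\in\cT$. For each chart there is a unique continuous function $\phi_u$ on its orthant, homogeneous of degree one, such that $u-\phi_u(\iota v)$ is bounded. This bound and the Lipschitz constant of $\phi_u$ are $O(\|u\|)$. The functions $\|u\|\cN_\infty\pm\phi_u$ are convex.
\end{proposition}

\begin{proof}
Uniqueness is clear. Assume $\|u\|=1$. For a suitable constant $C$, the two functions
\[
w_\pm=\pm u+\cN(g)+C|t|^2
\]
are plurisubharmonic on the chart minus the boundary. They satisfy
\begin{equation}\label{e:sum}
w_++w_-=2\cN_\infty(\iota v)+O(1).
\end{equation}
Let $M_\pm(v)$ be the maximum of $w_\pm$ on the real torus with coordinates $v$. It is convex and has at most linear growth. So $h_\pm(v)=\lim_{\kappa\to\infty}M_\pm(\kappa v)/\kappa$ exists, is convex and homogeneous, and
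\begin{equation}\label{e:upper}
w_\pm\leq M_\pm(0)+h_\pm(v)\leq h_\pm(v)+O(1).
\end{equation}

After enlarging $C$, the function $w_\pm-C\sum v_j$ is bounded above. It therefore extends plurisubharmonically to the polydisc. If all $v_j>0$, its maximum and its mean on the torus $\kappa v$ differ by $o(\kappa)$. This consequence of Harnack's inequality is the equivalence of the two definitions of Kiselman's directional Lelong numbers \cite{Kis}. Taking means in \eqref{e:sum} now gives
\[
h_++h_-=2\cN_\infty\circ\iota
\]
on the open orthant. Together with \eqref{e:sum} and \eqref{e:upper}, this shows that $w_\pm=h_\pm+O(1)$.

Define $\phi_u$ on the open orthant by $h_\pm=(\cN_\infty\pm\phi_u)\circ\iota$. The functions $h_\pm-C\sum v_j$ are convex and bounded above, so they are nonincreasing in each variable. Hence $\phi_u$ is Lipschitz, and it extends to the closed orthant. All constants are independent of $u$.
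\end{proof}

In particular, the slope along a disc exists for every $u\in\cT$, and it is a continuous linear form on $\cT$.

\begin{proposition}\label{p:apriori}
Any dense subset of $X$ contains finitely many points $P_1,\dots,P_l$ such that
\[
\|u\|\ll\|dd^cu\|_\Omega+\sum_j|u(P_j)|\qquad\text{for all }u\in\cT .
\]
\end{proposition}

\begin{proof}
Let $\cT'$ consist of the $u$ such that $\phi_u$ vanishes on the coordinate axes in each chart, and $\int u\,\Omega_0^n=0$ on each component of $X$. It is closed and has finite codimension.

Let $u\in\cT'$ with $\|dd^cu\|_\Omega\leq1$. The functions $\pm u+\cN(g)-2^{|\cI|}\sum g_i$ are $C\Omega_0$-plurisubharmonic on $X$, with $C$ independent of $u$. By Proposition \ref{p:recession}, they are locally bounded above near the smooth points of the boundary. So they extend across these points, and then across the remaining set of codimension two.

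Their integrals against $\Omega_0^n$ do not depend on $u$. On a compact connected K\"ahler manifold, the supremum of a $C\Omega_0$-plurisubharmonic function exceeds its mean by a bounded amount \cite[Chapter 8]{GZ}. Therefore $|u|\ll1+|g|$. This proves $\|u\|\ll\|dd^cu\|_\Omega$ on $\cT'$.

It follows that $dd^c$ has closed range and finite dimensional kernel on $\cT$. Choose the $P_j$ so that evaluation at them is injective on the kernel. The map $u\mapsto(dd^cu,(u(P_j))_j)$ is then injective with closed range, and the open mapping theorem applies.
\end{proof}

\subsection{Adelic divisors}\label{s:adelic}
We recall the definitions of \cite[Chapter 2]{YZ}, with real coefficients as in \cite{BuK}. Let $\cU$ be a normal integral scheme, flat and quasi-projective over $\Z$.

A \emph{model divisor} is an $\R$-Cartier divisor on a normal projective model containing $\cU$, together with a Green function that is invariant under complex conjugation. Here we only require $G+\log|h|^2$ to be continuous. A model divisor is \emph{nef} if its curvature current is semipositive and its degree on every integral curve, horizontal or vertical, is nonnegative.

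Fix an effective model divisor $\wh B$ whose support is the complement of $\cU$ and whose Green function is positive. The \emph{adelic divisors} are the completion of the model divisors for the topology with basic neighborhoods $\{-\epsilon\wh B\leq\wh E\leq\epsilon\wh B\}$. A limit of nef model divisors is called \emph{strongly nef}, and a difference of two strongly nef divisors is called \emph{integrable}.

The arithmetic intersection pairing extends to a symmetric multilinear form on integrable classes, which is nonnegative on strongly nef ones \cite[\S4.1]{YZ}. Both notions are preserved by restriction to subvarieties.

Now suppose that $\ol X=\cX(\C)$, where $\cX$ is a normal integral scheme, flat and projective over $\Z$. Suppose that the $D_i$ extend to effective $\Q$-Cartier divisors $\cD_i$ on $\cX$ such that
\begin{equation}\label{e:flat}
\bigcap_{i\in T}\cD_i\neq\emptyset\quad\Longrightarrow\quad\bigcap_{i\in T}D_i\neq\emptyset .
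\end{equation}
Let $\cU=\cX\setminus\bigcup\cD_i$. Take the $g_i$ invariant under conjugation, and put $\wh\cD_i=(\cD_i,g_i)$. Write $|\xi|_1=\sum_i\xi_i$ for $\xi\in|\Sigma|$.

Let $h=\max_{p\in P}p$, where $P$ is a finite set of rational linear forms on $\R^\cI$. Take $d$ sufficiently divisible, blow up the fractional ideal $\sum_p\mathcal O(d\,p(\cD))$, and normalize. On this model the maximum $h(\cD)$ of the divisors $p(\cD)$ is $\Q$-Cartier. We get a model divisor $h(\wh\cD)=(h(\cD),h(g))$. On any higher model, its multiplicity along a prime divisor $E$ is $h((\ord_E\cD_i)_i)$.

By \eqref{e:flat}, the vector $(\ord_E\cD_i)_i$ lies in $|\Sigma|$. So $h\mapsto h(\wh\cD)$ extends linearly, and it preserves inequalities that hold on $|\Sigma|$. Linear combinations of such $h$ approximate any continuous homogeneous function $\phi$ on $|\Sigma|$ within $\epsilon|\cdot|_1$. This defines an adelic divisor $\phi(\wh\cD)$. A bounded continuous invariant function $u$ on $X$ also defines an adelic divisor $(0,u)$, as a limit of functions with compact support.

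\begin{definition}
Let $\cT_0\subset\cT$ be the closed subspace of conjugation invariant $u$ for which the functions $\phi_u$ of the various charts glue to a function on $|\Sigma|$. For such $u$ we have $u-\phi_u(g)=O(\|u\|)$ by Proposition \ref{p:recession}, and we set
\[
\wh u=\phi_u(\wh\cD)+\big(0,\,u-\phi_u(g)\big).
\]
\end{definition}

The map $u\mapsto\wh u$ is linear. It sends $g_i$ to $\wh\cD_i$, and a smooth invariant function $u$ on $\ol X$ to $(0,u)$.

\subsection{The criterion}

\begin{theorem}\label{t:integrable}
There is a strongly nef divisor $\wh H$ such that $\|u\|\wh H\pm\wh u$ is strongly nef for every $u\in\cT_0$. In particular, every $\wh u$ is integrable. Intersection numbers of such divisors, with each other and with fixed integrable divisors, are continuous multilinear forms on $\cT_0$.
\end{theorem}

\begin{proof}
Let $\|u\|\leq1$. The constants below do not depend on $u$. Put
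\[
h=\phi_u+\cN_\infty,\qquad w=u+\cN(g)+C_1,
\]
where $C_1$ is chosen so that $0\leq w-h(g)\leq2C_1$. We have $dd^cw+\Omega_0\geq0$ on $X$. On each orthant of $|\Sigma|$, the function $h$ is convex and has Lipschitz constant at most $C_2$ for the $\ell^1$ norm.

We first write $h$ as a supremum of linear forms. Let $p\in\R^T$ be a subgradient of $h$ at an interior point of a maximal orthant $\R^T_{\geq0}$. Extend it by $p_i=-C_2$ for $i\notin T$. For every $\xi\in|\Sigma|$,
\[
p(\xi)\leq h(\xi_T)-C_2\sum_{i\notin T}\xi_i\leq h(\xi).
\]
Equality holds at the chosen point, so $h$ is the supremum of these forms on $|\Sigma|$. By compactness, for $0<\epsilon<\frac12$ there is a finite set $P_\epsilon$ of rational forms, with coefficients in $[-C_2-1,C_2+1]$, whose maximum $h_\epsilon$ satisfies
\[
h-\epsilon|\cdot|_1\leq h_\epsilon\leq h\qquad\text{on }|\Sigma| .
\]

Choose a model divisor $\wh A$ on $\cX$, with smooth curvature $\Omega_A$, such that:
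\begin{itemize}
\item $\wh A+p(\wh\cD)$ is nef for every $p$ with coefficients in $[-C_2-1,C_2+1]$;
\item $\Omega_A\geq\Omega_0\pm dd^c|g|_1$ on $X$.
\end{itemize}
A large multiple of an ample divisor with a positive metric will do, after adding a constant to its Green function. Put
\[
w_\epsilon=\max\big(w-2\epsilon|g|_1,\ h_\epsilon(g)\big).
\]
Where $\epsilon|g|_1>2C_1$, this equals $h_\epsilon(g)$. So $\wh E_\epsilon=\wh A+(h_\epsilon(\cD),w_\epsilon)$ is a model divisor.

We claim that $\wh E_\epsilon$ is nef. On $X$, the function $w_\epsilon$ is a maximum of $\Omega_A$-plurisubharmonic functions. The metric is continuous, so its curvature is semipositive across the boundary as well. Given an integral curve on the blow-up, there is a $p\in P_\epsilon$ such that the effective divisor $h_\epsilon(\cD)-p(\cD)$ does not contain it. Since $w_\epsilon\geq p(g)$, the degree of $\wh E_\epsilon$ on the curve is at least that of $\wh A+p(\wh\cD)$. This proves the claim.

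We have $0\leq w-w_\epsilon\leq2\epsilon|g|_1$. Hence $\wh E_\epsilon$ converges to $\wh H+\wh u$, where
\[
\wh H=\wh A+\cN_\infty(\wh\cD)+\big(0,\,\cN(g)-\cN_\infty(g)+C_1\big).
\]
So $\wh H+\wh u$ is strongly nef. The same argument applies to $-u$ and to $0$.

Finally, $2\wh u=(\wh H+\wh u)-(\wh H-\wh u)$ is a difference of two strongly nef divisors whose sum is $2\wh H$. Consider an intersection number whose factors are either strongly nef or of the form $\wh u$ with $\|u\|\leq1$. Expanding, we see that its absolute value is at most the number obtained by replacing each $\wh u$ by $\wh H$. This gives continuity.
\end{proof}

\section{Modularity of special divisors on all models}

We now combine the relations of Section 2 with the estimates of Sections 3 and 4.

\subsection{Convergence up to the boundary}

\begin{proposition}\label{p:U}
The functions $G_a(y)-\gamma_a$ and $u_a(y)$ belong to $\cT$. The series
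\[
U(\tau)=\sum_au_a(y)\,q^a
\]
converges absolutely in $\cT\otimes\C[L^\vee/L]$, locally uniformly in $\tau$, and it is modular.
\end{proposition}

\begin{proof}
Theorem \ref{t:curvature} and Lemma \ref{l:compare} give
\begin{equation}\label{e:thetabound}
e^{-2\pi my}\,\|\theta_a(y)\|_\Omega\ll e^{-\pi|m|y}.
\end{equation}
For compact $X$ this follows directly from \eqref{e:KM}. Together with Corollary \ref{c:growth}, it shows that $G_a(y)-\gamma_a\in\cT$. Next, the function
\begin{equation}\label{e:chi}
\chi_a=-\log|h_a|^2-\gamma_a+\sum_jf_j(a)\gamma_{a_j}
\end{equation}
is a Green function on $\ol X$ for a divisor supported on the boundary. So $\chi_a\in\cT$, and \eqref{e:ua} shows that $u_a(y)\in\cT$.

Apply Proposition \ref{p:apriori} to the set of generic points. We get
\[
\|u_a(y)\|\ll\|\theta_a(y)\|_\Omega+\sum_j|f_j(a)|+\sum_j|u_a(y)(P_j)| .
\]
After multiplication by $e^{-2\pi my}$, each of the three terms is summable over $a$. For the first this is \eqref{e:thetabound}. For the second it is the convergence of the $f_j$. The third consists of Fourier coefficients of smooth functions, by Proposition \ref{p:relations}.

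The same proposition gives the transformation law of $U$ at all generic points. It then holds everywhere by continuity.
\end{proof}

\subsection{Arbitrary compactifications}\label{s:proofgeom}

\begin{proof}[Proof of Theorem \ref{t:geom}]
Assume first that $\Gamma$ is as in Section 2. Choose $s$ so that its divisor on the Baily--Borel compactification contains neither the image of $S$ nor that of any $D$. Then $Z_S(o)$ is represented by the closure of $\alpha^*Z(o)$.

The map $S\dashrightarrow\ol X$ is defined at a very general point of $D$, and such a point lies on none of the countably many divisors $Z_S(a)$. Let $\nu_D$ be the slope along the transverse disc through it. Then $\ord_D(\alpha^*h_a)=\nu_D(-\log|h_a|^2)$. Put
\[
\widetilde Z_S(a,y)=Z_S(a)+\sum_D\nu_D\big(G_a(y)\big)\,D .
\]
Taking slopes in \eqref{e:ua} gives
\[
\widetilde Z_S(a,y)=\sum_jf_j(a)\widetilde Z_S(a_j,1)+\dv(\alpha^*h_a)+\sum_D\nu_D\big(u_a(y)\big)\,D .
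\]
The forms $\nu_D$ are continuous on $\cT$. So Proposition \ref{p:U} shows that
\[
\sum_a[\widetilde Z_S(a,y)]\,q^a=\sum_jf_j(\tau)\,[\widetilde Z_S(a_j,1)]+\sum_D\nu_D\big(U(\tau)\big)\,[D]
\]
converges in a finite dimensional space and is modular. By Corollary \ref{c:slope}, whose case $c=0$ also covers compact $X$, this series equals
\[
\Phi_S+\sum_D\Big(\vartheta_D+b\sum_a\phi_a(c,y)\,q^a\Big)[D].
\]
Here $b$ and $c$ are the invariants of $D$, with $b=0$ in Type I.

For each $D$ of Type III, subtract the modular function $\frac b2\uparrow\!(\Theta_{c^\perp}\otimes F_N)[D]$. For each $D$ of Type II, add $\frac b{12}E_2^*\uparrow\!(\Theta_{c^\perp/c})[D]$. By Lemma \ref{l:phi} the non-holomorphic parts cancel, and what remains is the series of the theorem.

For general $\Gamma$, choose a small neat normal subgroup $\Gamma'$ of finite index. Let $S'$ be the normalization of $S$ in a dominant component of $S^o\times_{X_\Gamma}X_{\Gamma'}$. This is a Galois cover of $S$, and $\Phi_S$ pulls back to $\Phi_{S'}$. A divisor $D$ pulls back to $d\sum D'$, where $d$ is the ramification index. Use the lifts of the disc of $D$ as discs for the $D'$. Since $\Gamma$ acts trivially on $L^\vee/L$, we have $\mathcal C_{D'}+\vartheta_{D'}=d(\mathcal C_D+\vartheta_D)$. So the series for $S$ pulls back to the series for $S'$. Pullback is injective on $\Cl(S)_\Q$, which finishes the proof.
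\end{proof}

If $S$ is toroidal, a nonzero $\lambda\in\Lambda_{D,1}$ would put the very general point of $D$ in the closure of a special divisor. This is impossible, so $\vartheta_D=0$ in that case.

\begin{proof}[Proof of Corollary \ref{c:criterion}]
Each component of $\vartheta_D$ is a finite sum of holomorphic modular forms on a congruence subgroup, of weights between $0$ and $n/2$. Modular forms of distinct weights are linearly independent. So $\sum_D\vartheta_D[D]$ has weight $k$ only if it is zero. Its coefficients are effective divisors on a projective variety, so it is zero only if every $\vartheta_D$ is zero.

For the last assertion, take a smooth projective toroidal compactification with a divisor of Type III. Blow up a torsion point of the open torus of this divisor, and let $D$ be the exceptional divisor. Along the disc of $D$, the limit of $x\cdot z$ is rational for every $x\in c^\perp\subset K$. So $\Lambda_{D,1}$ has rank $n-1>0$.
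\end{proof}

\subsection{Integral models}
Let $L$ be maximal and isotropic. If $\delta\in L$ is primitive isotropic and $\delta\cdot L=N\Z$, then $L+\Z\delta/N$ is even, so $N=1$. Thus $\delta$ lies in a unimodular hyperbolic plane. As a consequence, $\cM(\C)=\Gamma_L\backslash\D$ is connected, its boundary strata are geometrically connected, and its boundary modular curves have level one.

We use the toroidal compactifications $\cM^\Sigma$ of \cite[Theorem 4.1.5]{MP}, which are made explicit for maximal lattices in \cite[\S2.3]{Tay}. They have the following properties.
\begin{enumerate}
\item $\cM^\Sigma$ is a normal Deligne--Mumford stack, proper and flat over $\Z$. Its strata are flat over $\Z$ and extend those of the generic fiber. A refinement of fans induces a morphism of compactifications.
\item The completion along a boundary stratum is a finite quotient of the completion of a twisted torus embedding over a regular base. The base is finite over $\Z$ in Type III. In Type II it is a torsor under an abelian scheme over the modular curve.
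\end{enumerate}
If $\Sigma$ is simplicial, (2) shows that every Weil divisor is $\Q$-Cartier near the boundary. In particular, the boundary components and the closures $\ol\cZ(a)$ of the Cartier divisors $\cZ(a)$ are $\Q$-Cartier.

Choose a neat normal level subgroup, and let $X$ be a connected component of the resulting cover of $\cM_\Q$. Choose a $\Gamma_L$-admissible projective fan $\Sigma$ that is regular for this level. By barycentric subdivision before resolving, we arrange that each cone has at most one isotropic ray, and that the quotient of the cone complex by $\Gamma_L$ is a simplicial complex. Every nonempty intersection of boundary components of $\cM^\Sigma(\C)$ is then the closure of one connected stratum.

Let $\cX$ be a normal projective model of $X^\Sigma$ over $\Z$. After blowing up inside the special fibers and normalizing, we may assume that $\cX$ maps to the coarse space of $\cM^\Sigma$. Let the $\cD_i$ be the pullbacks of the boundary components. Condition \eqref{e:flat} follows from (1). So \S\ref{s:adelic} applies to the complex points of $X$.

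\begin{proof}[Proof of Theorem \ref{t:arith}]
Let $u\in\cT$ be conjugation invariant and pulled back from $\cM(\C)$. The restriction of $\phi_u$ to a face is determined by the growth of $u$ near any point of the corresponding stratum of $\cM^\Sigma(\C)$. It is locally constant along this connected stratum, so it does not depend on the chart. Hence $u\in\cT_0$.

Take $s$ defined on $\cM_\Q$, and take the $\gamma_a$ invariant under conjugation and under the covering group. By Proposition \ref{p:U} and the previous paragraph, $G_a(y)-\gamma_a$ and $u_a(y)$ lie in $\cT_0$. Define
\[
\wh\cZ(a,y)=\big(\ol\cZ(a),\gamma_a\big)+\big(G_a(y)-\gamma_a\big)^{\wedge}.
\]
This adelic divisor restricts to $(\cZ(a),G_a(y))$ on $\cU$. It is integrable by Theorem \ref{t:integrable}, and it does not depend on $\gamma_a$.

It does not depend on $\Sigma$ either. Indeed, all boundary components are flat. So under a refinement, $\cD_i$ and $\ol\cZ(a)$ pull back with the same boundary multiplicities as over $\C$. These multiplicities are also the ones that express $g_i$ and $\gamma_a$ through the Green functions of the finer fan, up to smooth functions.

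By Proposition \ref{p:relations}, on $\cX$ we have
\[
\dv h_a=\ol\cZ(a)-\sum_jf_j(a)\ol\cZ(a_j)+\sum_ib_i\cD_i
\]
for some $b_i\in\Q$. The function $\chi_a$ of \eqref{e:chi} differs from $\sum b_ig_i$ by a smooth function, so $\wh\chi_a=(\sum b_i\cD_i,\chi_a)$. Now \eqref{e:ua} and linearity give
\[
\wh\cZ(a,y)=\sum_jf_j(a)\wh\cZ(a_j,1)+\wh{\dv}\,h_a+\wh{u_a(y)} .
\]
Therefore
\[
\wh\Phi(\tau)=\sum_jf_j(\tau)\,[\wh\cZ(a_j,1)]+[\wh{U(\tau)}].
\]
Thus $\wh\Phi$ is, term by term, the image of the series $((f_j)_j,U)$. That series takes values in the direct sum of a finite dimensional space and $\cT_0\otimes\C[L^\vee/L]$. It converges absolutely there and is modular, by Proposition \ref{p:U}.

Finally, Corollary \ref{c:growth} shows that the multiplicity of $\wh\cZ(a,y)$ along $t_j=0$ is $\phi_a(c_j,y)$. Every rational ray occurs in some admissible choice of $\Sigma$, so the last assertion of the theorem is Lemma \ref{l:phi}.
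\end{proof}

\subsection{Intersection numbers}
Let $\wh\cL_0=-(\ol\cZ(o),\gamma_o)$ be the Hodge bundle with a fixed smooth metric. Write $\wh\cL=\wh\cL_0+(0,\rho)$, and let $\omega$ and $\omega_0$ be the curvatures of $\wh\cL$ and $\wh\cL_0$. For integrable divisors $\wh E_1,\dots,\wh E_j$ with smooth curvatures $\theta_1,\dots,\theta_j$, and $d=n+1-j$, we set
\begin{multline}\label{e:hodge}
\wh E_1\cdots\wh E_j\cdot\wh\cL^{\,d}=\wh E_1\cdots\wh E_j\cdot\wh\cL_0^{\,d}\\
+\frac12\sum_{l=0}^{d-1}\int_{X(\C)}\rho\;\theta_1\wedge\dots\wedge\theta_j\wedge\omega^l\wedge\omega_0^{d-1-l}.
\end{multline}
This is the usual formula for a change of metric; compare the relative energy of \cite{BuK}.

\begin{lemma}\label{l:energy}
The integral $\int_{X(\C)}|\rho|\,(\Omega+\omega)^n$ is finite.
\end{lemma}

\begin{proof}
On a chart, $\rho+\log r^2$ is smooth, so $\rho=O(\log(2+|v|))$. Since all $c_j\cdot c_l\geq0$ and $|Y|\ll r^2$, we have
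\[
(1+v_j)\,c_j\cdot Y\ll r^2,\qquad(1+v_j)(1+v_l)\,c_j\cdot c_l\ll r^2 .
\]
These inequalities bound $\omega=-dd^c\log r^2$. With Lemma \ref{l:compare}, they give $\Omega+\omega\ll dd^c\cN'(v)$, where
\[
\cN'(v)=\cN(v)-\sum_j\log(1+v_j).
\]

The function $\cN'$ is strictly convex. Up to a constant, the mass of $(dd^c\cN')^n$ over a set of $v$ is the volume of its image under $\nabla\cN'$. The gradient $p=\nabla\cN'(v)$ lies in the compact convex set
\[
P=\{p\mid p_j\geq-1\text{ for all }j,\ \ p\leq\cN_\infty\text{ on }\R_{\geq0}^n\}.
\]
By convexity,
\[
p(v)\geq\cN'(v)-\cN'(0)\geq\cN_\infty(v)-O(\log(2+|v|)).
\]
So for $|v|\geq B\geq2$, the point $p$ is within $O(B^{-1}\log B)$ of the boundary of $P$. The region $|v|\geq B$ therefore has mass $O(B^{-1}\log B)$. Summing over dyadic $B$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:numbers}]
The continuity in Theorem \ref{t:integrable} persists on $W$, because strongly nef classes restrict to strongly nef classes. So the assertions about the first number follow from Theorem \ref{t:arith}. This also handles the first term of \eqref{e:hodge}.

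By \eqref{e:thetabound}, the curvature $\sum_a\theta_a(y)q^a$ of $\wh\Phi$ converges absolutely for $\|\cdot\|_\Omega$. It is modular, being equal to $\sum_jf_j\,\theta_{a_j}(1)+dd^cU$. By Lemma \ref{l:energy}, the integrals in \eqref{e:hodge} are continuous multilinear forms for this norm.
\end{proof}

We end by showing that the passage to the limit over all models cannot be avoided by a choice of fan.

\begin{proposition}\label{p:sharp}
Let $L$ be isotropic, $n\geq2$, and $y$ large. On no smooth toroidal compactification is $G_o(y)$ the sum of a Green function for an $\R$-divisor and a function that is $o(|g|)$ at the boundary. In particular, it is not a Green function with log-log growth.
\end{proposition}

\begin{proof}
If it were, Corollary \ref{c:growth} would make $\phi_o(\cdot,y)$ linear on a maximal cone. A nonzero isotropic $x$ satisfies $|x\cdot Y|\gg|x|$ locally uniformly on $C_K$. So $\phi_o(\cdot,y)$ is real analytic, and it would be linear on all of $C_K$. The same inequality shows that
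\[
\sqrt y\,\phi_o(Y,y)\longrightarrow\frac{\sqrt{Q(Y)}}{2\pi}\qquad\text{as }y\to\infty .
\]
For $n\geq2$ the limit is not additive in $Y$. Hence $\phi_o(\cdot,y)$ is not linear for large $y$.
\end{proof}

\end{document}
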